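\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Weps}{W_\varepsilon}
\newcommand{\Eeps}{\mathcal{E}_\varepsilon}
\newcommand{\Act}{\mathcal{A}_{N,\varepsilon}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\err}{\mathsf{e}}
\newcommand{\dive}{\operatorname{div}}
\allowdisplaybreaks

\title{A necessary and sufficient condition for the approximation of the quadratic porous medium equation by repulsive particles}
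\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ particles in $\R^d$, sampled independently from a given density, which then move deterministically under a smooth nonnegative potential $W$ rescaled to have range $\eps$. Formally their density converges to the solution of the quadratic porous medium equation, whatever the shape of $W$. We determine when this is true. For any smooth compactly supported datum, and $N$ at most polynomial in $1/\eps$, convergence holds if and only if $\widehat W\geq0$ and $N\eps^d\to\infty$. In particular it fails, from every such datum, when $W$ is the standard mollifier. For the associated nonlocal equation, the limit $\eps\to0$ holds for all data if $\widehat W\geq 0$, and fails for generic data otherwise. Our convergence theorem also covers square integrable data and the Morse potential in all dimensions $d\geq2$. The main step is a nonlinear instability estimate. It shows that a negative Fourier mode dissipates a fixed amount of energy in vanishing time, after which too little energy is left to follow the porous medium flow.
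\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quadratic porous medium equation
\begin{equation}\label{eq:PME}
\partial_t\rho=\dive(\rho\nabla\rho)\qquad\text{in }\R^d
\end{equation}
is the basic continuum model for a population whose members avoid crowding, see \cite{Vaz}. Its usual justification starts from the particle system
\begin{equation}\label{eq:particles}
\dot x_i=-\frac1N\sum_{k\neq i}\nabla\Weps(x_i-x_k),\qquad \Weps(x)=\eps^{-d}W(x/\eps),\qquad i=1,\dots,N,
\end{equation}
where the potential $W$ is even, nonnegative and of unit mass. The empirical measure of the particles solves the nonlocal equation
\begin{equation}\label{eq:nonlocal}
\partial_t\mu=\dive(\mu\,\nabla\Weps*\mu),
\end{equation}
which formally becomes \eqref{eq:PME} as $\eps\to0$. There are three reasons to ask when this argument is correct.
\begin{itemize}
\item[(i)] \textbf{Modelling.} The precise form of the repulsion between individuals is rarely known. The formal argument says that it does not matter.
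\item[(ii)] \textbf{Numerics.} System \eqref{eq:particles} is a mesh-free scheme for \eqref{eq:PME}, and its user has to choose $W$, $N$ and $\eps$.
\item[(iii)] \textbf{Gradient flows.} Both \eqref{eq:PME} and \eqref{eq:nonlocal} are Wasserstein gradient flows \cite{AGS}. In general the energies are not uniformly semiconvex, so the standard stability theory does not apply.
\end{itemize}
Following Di Francesco, Iorio and Schmidtchen \cite{DIS}, we call the passage from \eqref{eq:nonlocal} to \eqref{eq:PME} the \emph{small interaction range limit}, and the passage from \eqref{eq:particles} to \eqref{eq:PME} the \emph{joint limit}.

Known results rely on a special structure of the potential. One group assumes that $W$ is a convolution square. In this setting Oelschl\"ager \cite{Oel} proved the joint limit towards smooth positive solutions. The small interaction range limit is due to Lions and Mas-Gallic \cite{LMG}, see also \cite{BE}, and it underlies the blob methods of \cite{CCP,CEW}. Very recently, Kim and Park \cite{KP} treated squares of smooth mollifiers, as well as higher porous medium exponents, in the whole regime $N\eps^d\to\infty$. They reach compactly supported data by means of a vanishing noise and suitably chosen initial laws. They also point out that this regime is expected to be sharp, in view of \cite{BL} on Brownian particles.

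A second group of results is one-dimensional and concerns potentials which are convex away from the origin. For the Morse potential $\frac12e^{-|x|}$, the joint limit of a variant of \eqref{eq:particles} is proven in \cite{DIS} when $N\eps^3$ is bounded below. When $N\eps$ is of order one, a different nonlinearity appears \cite{Oel,MS}. Rates for the small interaction range limit were obtained in \cite{CEFS,CGS} in one dimension, and in \cite{AZ} in any dimension.

The authors of \cite{DIS} present nonnegative radially decreasing potentials as the natural candidates for both limits, and they stress the problem of weakening the assumptions on $W$. On the other hand, physicists have observed that soft repulsive particles form crystals of clusters when the Fourier transform $\widehat W$ takes negative values \cite{LLWL,Del}. Constant densities are then linearly unstable. This does not decide the question, because the clusters live at scale $\eps$ and are invisible in a weak limit. To our knowledge, it had not been proven that any condition on the shape of a smooth nonnegative potential is needed.

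\medskip
We characterise the validity of both limits in every dimension. The potential is smooth with exponential decay or, for particles in dimension $d\geq2$, the Morse potential. The initial positions are independent with law $\rho_0$. Our results are the following.
\begin{enumerate}
\item \textbf{The joint limit.} Let $\rho_0$ be \emph{any} smooth compactly supported density, and let $N$ be at most polynomial in $1/\eps$. Then \eqref{eq:particles} converges to \eqref{eq:PME} if and only if
\begin{equation}\label{eq:condition}
\widehat W\geq0\qquad\text{and}\qquad N\eps^d\to\infty .
\end{equation}
This is Theorem \ref{thm:main}. For instance, with the radially decreasing potentials $c\exp(-1/(1-|x|^2))$ and $c\exp(-|x|^4)$, no power law $\eps=N^{-\nu}$ gives convergence from any such datum.
\item \textbf{The small interaction range limit.} Equation \eqref{eq:nonlocal} converges to \eqref{eq:PME} for all data if and only if $\widehat W\geq0$. Otherwise convergence fails for a generic datum of class $C^k$, for each $k\geq1$. The same holds for particles with $N\eps^d\to\infty$, however large $N$ is. This is Theorem \ref{thm:generic}.
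\end{enumerate}
Under \eqref{eq:condition}, convergence holds for all square integrable data with finite second moment and for all times (Theorem \ref{thm:convergence}). No noise, square root of $W$ or regularity of the free boundary is used.

The core of the paper is the necessity of $\widehat W\geq0$. We do not describe the clustered state, and use an energy balance instead. The solution of \eqref{eq:PME} spends all of its initial energy on spreading to infinity. Since $W\geq0$, the particles have no more energy than that to spend. Hence any energy lost at the microscopic scale must eventually be seen at the macroscopic one. It remains to prove that a fixed amount is lost. For this we follow the sampling noise, of size $(N\eps^d)^{-1/2}$, until it has grown to order one. This happens at different times in different places, and we have no uniform bound on the local density where it has already happened. We therefore compare the flow with a truncated one, in a distance that is insensitive to the uncontrolled particles. The device of absorbing a crude Gr\"onwall constant by errors of high order is borrowed from Grenier \cite{Gre}.

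For sufficiency we apply the entropy estimate of \cite{LMG} to the joint law of the particles. Entropies of joint laws are a familiar tool for stochastic systems \cite{FHM,KP}. The resulting bound only excludes oscillations at scale $\eps$, and a lemma of Allard \cite{All} deals with the larger scales.

Some questions remain open. We prove failure on a sufficiently long fixed time interval, and we do not identify the limit that replaces \eqref{eq:PME}. When $N$ is infinite or superpolynomial, we prove failure for generic data rather than for all data. Unbounded potentials are not treated.

\medskip
The material is arranged in the following way.
\begin{itemize}
\item Section \ref{sec:prelim} fixes the setting and proves the energy criterion for non-convergence.
\item Section \ref{sec:instability} proves the instability estimate, Proposition \ref{prop:instability}.
\item Section \ref{sec:convergence} proves convergence under \eqref{eq:condition}.
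\item Section \ref{sec:main} treats bounded $N\eps^d$ and proves Theorems \ref{thm:main} and \ref{thm:generic}.
\item Appendix \ref{app} contains the proofs of three auxiliary lemmas.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $\mathcal P_2$ for the probability measures on $\R^d$ with finite second moment, and $d_1,d_2$ for the Wasserstein distances. For a function $F$ we set $F_\eps=\eps^{-d}F(\cdot/\eps)$ and $\widehat F(\xi)=\int F(z)e^{-i\xi\cdot z}dz$.

\subsection{Admissible potentials}

\begin{defn}\label{def:kernel}
A \emph{smooth potential} is an even function $W\in C^\infty(\R^d)$ with $W\geq0$, $\int W=1$ and $|D^jW(z)|\leq C_je^{-c|z|}$ for some $c>0$ and all $j\geq0$. A potential is \emph{admissible} if it is smooth, or if $d\geq2$ and it is the Morse potential $c_de^{-|z|}$ of unit mass.
\end{defn}

Dilating $W$ amounts to multiplying $\eps$ by a constant, so for smooth potentials we assume $c=10$.

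\begin{ex}
\emph{Gaussians satisfy $\widehat W\geq0$. So does the Morse potential, for which $\widehat W=(1+|\xi|^2)^{-(d+1)/2}$. By Fourier inversion, a smooth potential with $\widehat W\geq0$ has $\partial_1^2W(0)<0<\partial_1^4W(0)$. The first inequality fails for $c\exp(-|z|^4)$. The second fails for the standard mollifier, since
\[
\exp\Big(-\frac1{1-|z|^2}\Big)=e^{-1}\Big(1-|z|^2-\frac12|z|^4+O(|z|^6)\Big).
\]}
\end{ex}

\subsection{The porous medium equation}

Set $E[\rho]=\frac12\int\rho^2$ and let $\rho_0\in\mathcal P_2\cap L^2$. By \cite[Theorems 11.1.4 and 11.2.5]{AGS}, there is exactly one $d_2$-continuous curve of densities $(\rho_t)_{t\geq0}$ starting from $\rho_0$ such that, in the sense of distributions,
\begin{equation}\label{eq:weakPME}
\partial_t\rho+\dive(\rho v)=0,\qquad \rho v=-\tfrac12\nabla\rho^2,\qquad\text{for some $v$ with }\int_0^\infty\!\!\int|v|^2\rho\,dx\,dt<\infty .
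\end{equation}
We call it the solution of \eqref{eq:PME}. It is the gradient flow of $E$, so its metric derivative satisfies $\int_0^T|\dot\rho_t|^2dt=E[\rho_0]-E[\rho_T]$. The smoothing estimate $\|\rho_T\|_{L^\infty}\leq CT^{-d/(d+2)}$, see \cite{Vaz}, gives $E[\rho_T]\to0$. Therefore
\begin{equation}\label{eq:budgetPME}
\int_0^\infty|\dot\rho_t|^2\,dt=E[\rho_0].
\end{equation}

\subsection{The particle scheme}

A \emph{regime} is a sequence $(N_j,\eps_j)$ with $N_j\in\mathbb N\cup\{\infty\}$, $N_j\to\infty$ and $\eps_j\to0$. All limits are taken along it, and we usually omit $j$. If $N<\infty$, we let $\mu_t$ be the empirical measure of the solution of \eqref{eq:particles}, with $x_1(0),\dots,x_N(0)$ independent and of law $\rho_0$. If $N=\infty$, which we allow only for smooth potentials, we let $\mu_t$ solve \eqref{eq:nonlocal} with $\mu_0=\rho_0$. In both cases we set $v_t=-\nabla\Weps*\mu_t$, with $\nabla W(0)=0$.

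For smooth potentials, $\mu_t$ is the push-forward of $\mu_0$ by the flow $X_t$ of $v_t$, and it depends continuously on $\mu_0$ in $d_1$, see \cite{Dob}. The Morse potential is the sum of $-c_d|z|$ and a function with bounded Hessian. Hence $(v_t(x)-v_t(y))\cdot(x-y)\geq-C_\eps|x-y|^2$, so that distinct particles never collide. Thus \eqref{eq:particles} has a global, smooth and injective flow on the set of distinct configurations.

The energy $\Eeps[\mu]=\frac12\iint\Weps(x-y)\,d\mu(x)\,d\mu(y)$ satisfies
\begin{equation}\label{eq:energy}
\Eeps[\mu_T]+\int_0^T\!\!\int|v_t|^2d\mu_t\,dt=\Eeps[\mu_0].
\end{equation}
The diagonal contributes the constant $W(0)/(2N\eps^d)$ to $\Eeps$. The remaining part is nonnegative, and its initial expectation is at most $\frac12\int\rho_0\,\Weps*\rho_0\leq E[\rho_0]$. Consequently
\begin{equation}\label{eq:budget}
\EE\int_0^\infty\!\!\int|v_t|^2d\mu_t\,dt\leq E[\rho_0],\qquad \EE\,\Eeps[\mu_0]\leq E[\rho_0]+\frac{W(0)}{2N\eps^d}.
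\end{equation}

\begin{defn}\label{def:convergence}
The scheme \emph{converges} from $\rho_0$ if $\sup_{t\leq T}d_1(\mu_t,\rho_t)\to0$ in probability for every $T$. It \emph{fails} from $\rho_0$ if there are $T,c>0$ such that
\[
\liminf\PP\Big(\sup_{t\leq T}d_1(\mu_t,\rho_t)\geq c\Big)>0 .
\]
\end{defn}

Failure excludes convergence along every subsequence.

\subsection{An energy criterion for failure}

We measure the energy lost in an initial layer by
\[
\Act[\rho_0]=\EE\int_0^\eps\!\!\int|v_t|^2d\mu_t\,dt .
\]

\begin{lem}\label{lem:criterion}
Let $W$ be admissible and $\rho_0\in\mathcal P_2\cap L^2$. If $\liminf\Act[\rho_0]>0$, then the scheme fails from $\rho_0$.
\end{lem}

\begin{proof}
Fix $0<\delta<\liminf\Act[\rho_0]$. By \eqref{eq:budgetPME} there are times $0<t_0<\dots<t_k=T$ such that
\[
\Sigma(\rho):=\sum_{i=1}^k\frac{d_2(\rho_{t_{i-1}},\rho_{t_i})^2}{t_i-t_{i-1}}>E[\rho_0]-\frac\delta2 .
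\]
Since $d_2$ is lower semicontinuous with respect to $d_1$, there is $c>0$ such that $\Sigma(\mu)>E[\rho_0]-\delta/2$ whenever $\sup_{t\leq T}d_1(\mu_t,\rho_t)<c$. On the other hand, $\Sigma(\mu)\leq\int_{t_0}^T\int|v_t|^2d\mu_t\,dt$. Eventually $\eps<t_0$ and $\Act[\rho_0]>\delta$, and then \eqref{eq:budget} gives $\EE\,\Sigma(\mu)\leq E[\rho_0]-\delta$. Markov's inequality yields
\[
\PP\Big(\sup_{t\leq T}d_1(\mu_t,\rho_t)<c\Big)\leq\frac{E[\rho_0]-\delta}{E[\rho_0]-\delta/2}<1.\qedhere
\]
\end{proof}

\section{Potentials with a negative Fourier mode: instability and loss of energy}\label{sec:instability}

In this section $W$ is a smooth potential and $\widehat W$ takes a negative value. We set
\[
\omega(\xi)=-|\xi|^2\widehat W(\xi),\qquad\lambda=\max\omega=\omega(\xi_*)>0 .
\]

\begin{prop}[Loss of energy]\label{prop:instability}
Given $K,M,R>0$, there is $\delta=\delta(W,K,M,R)>0$ with the following property. Let $\rho_0\in C^\infty$ be a probability density supported in $\overline B_R$, with $\|\rho_0\|_{C^1}\leq M$.
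\begin{itemize}
\item[(a)] If $N\eps^d\to\infty$ and $N\eps^d\leq\eps^{-K}$, then $\liminf\Act[\rho_0]>\delta$.
\item[(b)] If $\eps^{-2K}\leq N\eps^d\leq\infty$, then there are phases $\vartheta=\vartheta_j$ such that $\liminf\Act[\rho_0^\vartheta]>\delta$, where
\[
\rho_0^\vartheta(x)=\rho_0(x)\Big(1+\eps^{K/2}\big(\cos(\xi_*\cdot x/\eps+\vartheta)-c_\vartheta\big)\Big)
\]
and $c_\vartheta$ is chosen so that $\rho_0^\vartheta$ has unit mass.
\end{itemize}
\end{prop}

We prove both cases at once, in three steps.
\begin{itemize}
\item We subtract a smooth background motion and estimate the linearised displacement.
\item We truncate the nonlinearity at a small amplitude, and show that the truncated displacement equals the linear one up to a quadratic error.
\item We show that the true flow stays close to the truncated one for most particles, until the displacement reaches a small fixed size.
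\end{itemize}

In case (a) we set $n=N\eps^d$. In case (b) we set $n=\eps^{-K}$, and we start from $\rho_0^\vartheta$ with $\vartheta$ uniformly distributed in $[0,2\pi]$. Expectations then include the average over $\vartheta$, and it suffices to bound the averaged loss. In both cases the initial perturbation has size $n^{-1/2}$. We set
\[
S=\frac{\log n}{\lambda},\qquad\gamma=\frac12\min\Big\{\frac1K,\frac1{2d+2}\Big\},\qquad\text{so that}\quad\eps\leq n^{-2\gamma},\quad S\leq\frac K\lambda\log\frac1\eps .
\]
In this section $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Constants $C,c$ depend only on $W,K,M,R$ and on their indices. All statements hold for $j$ large, with a threshold that may depend on everything.

\subsection{Microscopic variables and linear estimates}

We put $x=\eps a$ and $t=\eps^2s$. Let $m$ be $\eps^{-d}$ times the push-forward of $\mu_0$ by $x\mapsto x/\eps$, and write
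\[
m=\varrho+\eta,\qquad\varrho(a)=\rho_0(\eps a),\qquad Y(a,s)=\eps^{-1}X_{\eps^2s}(\eps a).
\]
We assume $\max\varrho=1$. In general one divides $m$ and multiplies $s$ by $\max\rho_0\in[|B_R|^{-1},M]$, which only changes constants. The flow satisfies $Y(a,0)=a$ and
\begin{equation}\label{eq:Y}
\partial_sY(a)=-\int\nabla W(Y(a)-Y(b))\,dm(b),\qquad \eps^d\int_0^S\!\!\int|\partial_sY|^2dm\,ds=\int_0^{\eps^2S}\!\!\int|v_t|^2d\mu_t\,dt .
\end{equation}
Note that $\eps^2S\leq\eps$. The next two lemmas are proven in Appendix \ref{app}.

\begin{lem}[Background motion]\label{lem:background}
There is a deterministic smooth map $\overline Y$ on $\R^d\times[0,S]$ with $\overline Y(a,0)=a$ such that, setting $Z(a,b)=\overline Y(a)-\overline Y(b)$,
\[
\partial_s\overline Y(a)=-\int\nabla W(Z(a,b))\varrho(b)\,db+\bar r(a),
\]
where $|\bar r|+|D\bar r|\leq n^{-1}$. Moreover $|D^i\partial_s\overline Y|\leq n^{-\gamma}/S$ for $0\leq i\leq d+1$.
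\end{lem}

The linearisation of \eqref{eq:Y} around the constant density $1$ is the operator $\cK u=D^2W*u$ on vector fields. We write $e^{\tau\cK}u=u+\Gamma_\tau*u$ and $g_\tau=e^{\tau\cK}\nabla W$, so that $\widehat g_\tau=i\xi\widehat We^{\tau\omega}$. The growth of the perturbation is described by
\[
V(\tau)=\|g_\tau\|_{L^2(\R^d)}\quad\text{in case (a)},\qquad V(\tau)=e^{\lambda\tau}\quad\text{in case (b)}.
\]
Its initial size near a point $a$ is measured by
\[
\beta(a)=\sup\Big\{\int F\,d\eta:\ |F|+|DF|\leq e^{-|\cdot-a|}\Big\}.
\]

\begin{lem}[Linear estimates]\label{lem:linear}
Let $\kappa>0$, $2\leq p<\infty$ and $a\in\R^d$.
\begin{itemize}
\item[(i)] $\log V$ is Lipschitz, and $c_\kappa e^{(\lambda-\kappa)(\tau-\tau')}\leq V(\tau)/V(\tau')\leq e^{\lambda(\tau-\tau')}$ for $0\leq\tau'\leq\tau$.
\item[(ii)] There is $\alpha=\alpha(W,\kappa)\in(0,\frac14]$ such that $\int\sup_{\tau'\leq\tau}|\Gamma_{\tau'}(z)|\,e^{2\alpha|z|}dz\leq C_\kappa e^{(\lambda+\kappa)\tau}$.
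\item[(iii)] For deterministic $F$ with $|F|\leq e^{-|\cdot-a|}$, for $i\leq d+1$ and for $\tau\leq S$,
\[
\Big\|\int F\,d\eta\Big\|_p\leq C_pn^{-1/2},\qquad\|\beta(a)\|_p\leq C_pn^{-2\gamma},\qquad\|D^ig_\tau*\eta(a)\|_p\leq C_pn^{-1/2}V(\tau).
\]
\item[(iv)] If $\varrho(a)\geq\frac12$ and $\tau\leq S-1$, then $\big\|\int_0^1g_{\tau+\varrho(a)s}*\eta(a)\,ds\big\|_2\geq cn^{-1/2}V(\tau)$.
\end{itemize}
\end{lem}

From now on $\kappa=\gamma\lambda/12$, and $\alpha$ is as in (ii). For a field $F$ which is Lipschitz in space, we use the local norm
\[
[F](a,s)=\sup_{s'\leq s}\ \operatorname*{ess\,sup}_{b\in\R^d}\ e^{-|a-b|}\big(|F|+|DF|\big)(b,s').
\]
Both $\log[F]$ and $\log\beta$ are $1$-Lipschitz in $a$. If $F(\cdot,0)=0$, the embedding $W^{d+1,1}\subset W^{1,\infty}$ on unit balls gives
\begin{equation}\label{eq:sobolev}
\|[F](a,s)\|_p\leq C\sum_{i\leq d+1}\int_0^s\sup_b\|D^i\partial_sF(b,s')\|_p\,ds'.
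\end{equation}

For each $a$, let $\ell^a$ solve the linear equation with coefficient frozen at $a$:
\[
\partial_s\ell^a=\varrho(a)\cK\ell^a-\nabla W*\eta,\qquad\ell^a(\cdot,s)=-\int_0^sg_{\varrho(a)s'}*\eta\,ds'.
\]
Given a parameter $r\in(0,\gamma/4]$, to be fixed later, we define the \emph{local amplitude}
\[
A(a,s)=n^{-1/2}V(\tilde\varrho(a)s),\qquad\tilde\varrho=\max\{\varrho,1-r\}.
\]
Lemma \ref{lem:linear}(i),(iii) and \eqref{eq:sobolev} imply, for $s\leq S$,
\begin{equation}\label{eq:ell}
\|[\ell^a](a,s)\|_p\leq C_pA(a,s),\qquad cn^{-1/2}\leq A(a,s)\leq Cn^{-1/2}e^{\lambda s}.
\end{equation}

\subsection{The truncated flow}

Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. For $\theta\in(0,1)$ we set
\begin{align*}
\Phi(z,h)&=D^2W(z)h+\chi(h/\theta)\big(\nabla W(z+h)-\nabla W(z)-D^2W(z)h\big),\\
\mathcal N[u](a)&=-\int\Phi\big(Z(a,b),u(a)-u(b)\big)\,dm(b),\\
f(a)&=-\int\nabla W(Z(a,b))\,d\eta(b)-\bar r(a).
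\end{align*}
We also use the random cut-off $\zeta=\min\{1,\log_+(n^{-\gamma}/\beta)\}$. It is $1$-Lipschitz, and
\begin{equation}\label{eq:localmass}
\beta(a)\leq n^{-\gamma}\quad\text{and}\quad\int e^{-|a-b|}dm(b)\leq C\qquad\text{whenever }\zeta(a)>0 .
\end{equation}
Let $u$ solve
\begin{equation}\label{eq:u}
\partial_su=f+\cK(\varrho u)+\mathcal R,\qquad\mathcal R=\zeta\big(\mathcal N[u]-\cK(\varrho u)\big),\qquad u(\cdot,0)=0 .
\end{equation}
The right-hand side is globally Lipschitz in $u$ for the uniform norm, because $m$ has finite mass. Hence $u$ exists on $[0,S]$. By Gr\"onwall's inequality it has, for each fixed $j$, a deterministic bound in $W^{1,\infty}$. The \emph{truncated flow} $\widetilde Y=\overline Y+u$ satisfies
\begin{equation}\label{eq:Ytilde}
\partial_s\widetilde Y(a)=-\int\Big(\nabla W(Z(a,b))+\Phi\big(Z(a,b),u(a)-u(b)\big)\Big)dm(b)\qquad\text{if }\zeta(a)=1 .
\end{equation}
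The integrand equals $\nabla W(\widetilde Y(a)-\widetilde Y(b))$ when $|u(a)-u(b)|\leq\theta/2$.

\begin{lem}[Quadratic error]\label{lem:truncated}
There is $\theta\in(0,1)$, independent of $p$ and $r$, such that for all $a\in\R^d$, $s\leq S$ and $2\leq p<\infty$,
\[
\|[u-\ell^a](a,s)\|_p\leq C_p\big(A(a,s)^2+n^{-\gamma/2}A(a,s)\big).
\]
\end{lem}

\begin{proof}
In this proof, constants without an index do not depend on $p$, $\theta$ or $r$. We write $U=[u]$.

\smallskip\noindent\underline{Step 1 -- The error terms.} Let $\zeta(a)>0$ and $h=u(a)-u(b)$. We decompose
\begin{align*}
\cK(\varrho u)(a)-\mathcal N[u](a)={}&\int\big(D^2W(Z)-D^2W(a-b)\big)h\,dm(b)+\int D^2W(a-b)h\,d\eta(b)\\
&+(D^2W*\varrho)(a)\,u(a)+\int\big(\Phi(Z,h)-D^2W(Z)h\big)\,dm(b).
\end{align*}
We have $|h|+|Du(a)|+|Du(b)|\leq2e^{|a-b|}U(a)$. By Lemma \ref{lem:background}, both $Z-(a-b)$ and its derivative in $a$ are $O(n^{-\gamma})$. Also $|D\varrho|\leq C\eps$. Together with \eqref{eq:localmass}, this shows that the first three terms and their derivatives in $a$ are bounded by $Cn^{-\gamma}U(a)$. By Taylor's formula, the last integrand and its derivative in $a$ are bounded by
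\[
Ce^{-10|a-b|}\min\{\theta,|h|\}\big(|h|+|Du(a)|\big)\leq Ce^{-8|a-b|}\min\{\theta,U(a)\}\,U(a).
\]
Therefore, almost everywhere in $\R^d$,
\begin{equation}\label{eq:R}
|\mathcal R|+|D\mathcal R|\leq C\big(n^{-\gamma}+\min\{\theta,U\}\big)U .
\end{equation}
Next, $f+\bar r+\nabla W*\eta$ vanishes at $s=0$, and $|D_a^i\partial_s\nabla W(Z)|\leq Cn^{-\gamma}S^{-1}e^{-|a-b|}$ for $i\leq d+1$. Lemma \ref{lem:linear}(iii) and \eqref{eq:sobolev} give
\begin{equation}\label{eq:f}
\|[f+\nabla W*\eta](a,s)\|_p\leq C_pn^{-\gamma-1/2}.
\end{equation}

\smallskip\noindent\underline{Step 2 -- Duhamel's formula.} For fixed $a$,
\[
\partial_s(u-\ell^a)=\varrho(a)\cK(u-\ell^a)+H^a+(f+\nabla W*\eta),\qquad H^a=\mathcal R+\cK\big((\varrho-\varrho(a))u\big).
\]
At a point $b$, the second term of $H^a$ and its derivative are bounded by $C\eps(1+|a-b|)U(b)$. Since $U$ varies by a bounded factor on unit balls, \eqref{eq:R} yields
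\[
[H^a](b,s)\leq C\int e^{-|b-b'|}(1+|a-b'|)\big(n^{-\gamma}U+\min\{\theta,U\}U\big)(b',s)\,db'.
\]
At the point $(b',s)$ we have $U\leq[\ell^{b'}]+[u-\ell^{b'}]$. Considering which of these two terms is larger, we find
\[
\min\{\theta,U\}U\leq4[\ell^{b'}]^2+2\theta[u-\ell^{b'}].
\]
Now set
\[
w(a,s)=\|[u-\ell^a](a,s)\|_p,\qquad B(a,s)=A(a,s)^2+n^{-\gamma-1/2}e^{(\lambda+2\kappa)s}.
\]
We apply Duhamel's formula and Minkowski's inequality, and use Lemma \ref{lem:linear}(ii), \eqref{eq:ell}, \eqref{eq:f}, $\varrho(a)\leq1$ and $n^{-\gamma}\leq\theta$. This gives
\begin{equation}\label{eq:duhamel}
w(a,s)\leq C\int_0^se^{(\lambda+\kappa)(s-s')}\sup_b\Big(e^{-\alpha|a-b|}\big(\theta w+C_pB\big)(b,s')\Big)ds'.
\end{equation}

\smallskip\noindent\underline{Step 3 -- Absorption.} We have $2(\lambda-\kappa)(1-r)\geq\lambda+2\kappa$, and $\log A$ is $C\eps S$-Lipschitz in $a$. Hence Lemma \ref{lem:linear}(i) implies
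\[
B(b,s')\leq Ce^{\alpha|a-b|}e^{-(\lambda+2\kappa)(s-s')}B(a,s)\qquad\text{for }s'\leq s\leq S .
\]
By \eqref{eq:duhamel}, the finite quantity $Q=\sup_{\R^d\times[0,S]}w/B$ satisfies $Q\leq C\theta Q+C_p$. We fix $\theta$ with $C\theta\leq\frac12$ and obtain $w\leq C_pB$. Finally,
\[
n^{-1/2}e^{(\lambda+2\kappa)s}\leq Ce^{(3\kappa+r\lambda)S}A(a,s)\leq Cn^{\gamma/2}A(a,s),
\]
which completes the proof.
\end{proof}

\subsection{Comparison with the true flow}

We call a label $a$ \emph{regular} at time $s$ if $\zeta(a)=1$ and $[u](a,s)\leq\theta/4$. The set $\cI_s$ of irregular labels increases with $s$. If $\cI_s$ meets $B(a,1)$, then $\beta(a)\geq e^{-2}n^{-\gamma}$ or $[u](a,s)\geq\theta/(4e)$. By Markov's inequality, Lemma \ref{lem:linear}(iii), Lemma \ref{lem:truncated} and \eqref{eq:ell}, this event has probability at most $C_pA(a,s)^p$ for every $p$. (The bound is trivial if $A(a,s)\geq1$.) Since $\|m(B(a,1))\|_2\leq C$, the Cauchy--Schwarz inequality gives
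\begin{equation}\label{eq:irregular}
\EE\,m\big(\cI_s\cap B(a,1)\big)\leq C_kA(a,s)^k\qquad\text{for every }k\geq1 .
\end{equation}
We measure the distance between the two flows by
\[
\err(a,s)=\begin{cases}\min\big\{1,\ \sup_{s'\leq s}|Y-\widetilde Y|(a,s')\big\}&\text{if }a\notin\cI_s,\\ 1&\text{if }a\in\cI_s,\end{cases}
\]
which is nondecreasing in $s$. If $\err(a,s)<1$, then $|Y(a,s)-a|\leq2$. In particular $\err(\cdot,s)=1$ on the set of labels that have travelled far,
\[
\cT_s=\{b:\ |Y(b,s)-b|>\eps^{-1/2}\}.
\]
The next estimate is linear, although we know nothing about the concentration of the particles with $\err=1$.

\begin{lem}\label{lem:comparison}
There is a constant $\Lambda$, independent of $r$, with the following property. If $\psi>0$ is bounded and $\log\psi$ is $\sqrt\eps$-Lipschitz, then for $s\leq S$
\begin{equation}\label{eq:comparison}
\int\psi\,\err(\cdot,s)\,dm\leq\int_{\cI_s}\psi\,dm+\Lambda\int_0^s\Big(\int\psi\,\err(\cdot,s')\,dm+\|\psi\|_{L^\infty}\,m(\cT_{s'})\Big)ds'.
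\end{equation}
\end{lem}

\begin{proof}
By the definition of $\err$,
\[
\err(a,s)\leq\mathbf 1_{\cI_s}(a)+\int_0^s\mathbf 1_{\{\err(a,s')<1\}}\,|\partial_s(Y-\widetilde Y)(a,s')|\,ds'.
\]
Fix a time at which $\err(a)<1$, and compare the integrands in \eqref{eq:Y} and \eqref{eq:Ytilde}. If $\err(b)<1$, then $|u(a)-u(b)|\leq\theta/2$, and the integrands differ by at most $Ce^{-|a-b|}(\err(a)+\err(b))$. If $\err(b)=1$, we bound them separately by $Ce^{-|a-Y(b)|}$ and $Ce^{-|a-b|}$. For the latter we use $|u(a)-u(b)|\leq e^{|a-b|}$. Hence
\[
|\partial_s(Y-\widetilde Y)(a)|\leq C\int\Big(\big(\err(a)+\err(b)\big)e^{-|a-b|}+\err(b)\,e^{-|a-Y(b)|}\Big)dm(b).
\]
We integrate against $\psi(a)\,dm(a)$ over $\{\err<1\}\subset\{\zeta=1\}$. By \eqref{eq:localmass}, the term containing $\err(a)$ contributes at most $C\int\psi\,\err\,dm$. Again by \eqref{eq:localmass}, every unit ball which meets $\{\zeta=1\}$ has mass at most $C$, so that
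\[
\int_{\{\zeta=1\}}\psi(a)e^{-|a-y|}dm(a)\leq C\psi(y)\qquad\text{for every }y\in\R^d .
\]
The other two terms thus contribute at most $C\int\big(\psi(b)+\psi(Y(b))\big)\err(b)\,dm(b)$. It remains to note that $\psi(Y(b))\leq e\,\psi(b)$ unless $|Y(b)-b|>\eps^{-1/2}$.
\end{proof}

\subsection{The loss of energy}

\begin{proof}[Proof of Proposition \ref{prop:instability}]
We fix
\[
L=2\Lambda+3\lambda,\qquad r=\frac{\gamma\lambda}{4L}.
\]
Let $\sigma\in(0,1)$ be a small number; the constants below do not depend on it. Choose $\tau$ with $V(\tau)=\sigma n^{1/2}$, and set $s_a=\tau/\tilde\varrho(a)$. Thus $A(a,s_a)=\sigma$. By Lemma \ref{lem:linear}(i) we have $\tau/S\to\frac12$. Hence $s_a\leq(\frac12+r)S\leq S-3$, and $a\mapsto s_a$ is $C\eps S$-Lipschitz.

\smallskip\noindent\underline{Step 1 -- Few particles travel far.} The support of $m$ is covered by $C\eps^{-d}$ unit balls. Since $A\leq Ce^{\lambda(s-S/2)}$, estimate \eqref{eq:irregular} with $k=2L/\lambda$ gives $\eps^d\,\EE\,m(\cI_s)\leq Ce^{2L(s-S/2)}$. We use \eqref{eq:comparison} with $\psi=1$, and recall that $m(\cT_s)\leq\int\err(\cdot,s)\,dm$. As $L>\Lambda$, Gr\"onwall's inequality yields
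\[
\eps^d\,\EE\,m(\cT_s)\leq Ce^{2L(s-S/2)}.
\]
On the other hand, $\int_0^S|\partial_sY(b)|^2ds\geq1/(\eps S)$ for $b\in\cT_s$. So \eqref{eq:Y} and \eqref{eq:budget} give $\eps^d\,\EE\,m(\cT_s)\leq C\eps S\leq n^{-\gamma}$. The geometric mean of the two bounds is
\begin{equation}\label{eq:travellers}
\eps^d\,\EE\,m(\cT_s)\leq Cn^{-\gamma/2}e^{L(s-S/2)}.
\end{equation}

\smallskip\noindent\underline{Step 2 -- The two flows are close up to the times $s_b+2$.} We apply \eqref{eq:comparison} with $\psi(b)=e^{Ls_b}$, multiply by $\eps^de^{-Ls}$, integrate over $[0,S]$ and take expectations. Since $\|\psi\|_{L^\infty}\leq e^{LS/2}n^{\gamma/4}$ and $\Lambda/L\leq\frac12$, estimate \eqref{eq:travellers} shows that
\[
J:=\eps^d\,\EE\int_0^S\!\!\int e^{L(s_b-s)}\err(b,s)\,dm(b)\,ds
\]
satisfies
\[
J\leq\frac J2+CSn^{-\gamma/4}+C\sup_a\int_0^Se^{L(s_a-s)}\,\EE\,m\big(\cI_s\cap B(a,1)\big)\,ds .
\]
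For $s\geq s_a$ we have $A(a,s)\leq\sigma e^{\lambda(s-s_a)}$, and we use \eqref{eq:irregular} with $k=2$. For $s\leq s_a$ we have $A(a,s)\leq C\sigma e^{-\lambda(s_a-s)/2}$, and we use it with $k=4L/\lambda$. As $L\geq3\lambda$, the last integral is at most $C\sigma^2$. Since $\err$ is nondecreasing in time, we conclude that
\begin{equation}\label{eq:close}
\eps^d\,\EE\int\err(b,s_b+2)\,dm(b)\leq CJ\leq C\sigma^2+o(1).
\end{equation}

\smallskip\noindent\underline{Step 3 -- The truncated flow moves.} Let $\mathcal G=\{\varrho\geq1-r\}$. The Lipschitz bound on $\rho_0$ gives $\eps^d|\mathcal G|\geq c$. Fix $a\in\mathcal G$, so that $\varrho(a)s_a=\tau$. For a field $F$, write $\Delta_aF=F(\cdot,s_a+1)-F(\cdot,s_a)$. Lemma \ref{lem:linear}(iv), \eqref{eq:ell} and Lemma \ref{lem:truncated} give
\[
\|\Delta_a\ell^a(a)\|_2\geq c_0\sigma,\qquad\|[\ell^a](a,s_a+1)\|_4\leq C\sigma,\qquad\|[u-\ell^a](a,s_a+1)\|_2\leq C\sigma^2+o(1).
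\]
By the Paley--Zygmund inequality, $|\Delta_a\ell^a(a)|\geq c_0\sigma/2$ with probability at least $2c_1>0$. If $C_1$ is large and $\sigma$ is small, Markov's inequality shows that with probability at least $c_1$ we have in addition
\[
[\ell^a](a,s_a+1)\leq C_1\sigma,\qquad[u-\ell^a](a,s_a+1)\leq c_0\sigma/100,\qquad\beta(a)\leq n^{-\gamma}.
\]
Consider this event. By the first bound, $|\Delta_a\ell^a|\geq c_0\sigma/4$ on a ball $B(a,c_2)$, with $c_2\in(0,1)$ independent of $\sigma$. By the second bound and Lemma \ref{lem:background}, $|\Delta_a\widetilde Y|\geq c_0\sigma/8$ on that ball. By the third bound, the ball has $m$-measure at least $c$. Therefore
\begin{equation}\label{eq:moves}
\EE\int_{B(a,1)}\min\{1,|\Delta_a\widetilde Y|\}\,dm\geq c\sigma\qquad\text{for all }a\in\mathcal G .
\end{equation}

\smallskip\noindent\underline{Step 4 -- Conclusion.} Let $D(b)=\big(\int_0^S|\partial_sY(b,s)|^2ds\big)^{1/2}$. For $b\in B(a,1)$ we have $s_a+1\leq s_b+2$, and hence
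\[
D(b)\geq|\Delta_aY(b)|\geq\min\{1,|\Delta_a\widetilde Y(b)|\}-2\err(b,s_b+2).
\]
We integrate over $b\in B(a,1)$ and $a\in\mathcal G$. Then \eqref{eq:close} and \eqref{eq:moves} give
\[
\eps^d\,\EE\int D\,dm\geq c\sigma-C\sigma^2-o(1).
\]
We fix $\sigma$ so that $C\sigma\leq c/2$. Since $\eps^dm$ is a probability measure, Jensen's inequality gives $\liminf\eps^d\,\EE\int D^2dm\geq(c\sigma/2)^2$. By \eqref{eq:Y}, this proves the proposition.
\end{proof}

\section{Positive definite potentials: convergence of the scheme}\label{sec:convergence}

\begin{thm}\label{thm:convergence}
Let $W$ be admissible and assume \eqref{eq:condition}. Then the scheme converges from every $\rho_0\in\mathcal P_2\cap L^2$.
\end{thm}

In this section $\widehat W\geq0$, and so $W(0)>0$. As $W\geq0$, it follows that $\eps^{-d}\sum_Q\mu(Q)^2\leq C\Eeps[\mu]$, where the sum runs over a grid of cubes of side $\eps$. With $|F|_*=\sum_{k\in\mathbb Z^d}\sup_{k+[0,1]^d}|F|$, Young's inequality for sequences gives
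\begin{equation}\label{eq:amalgam}
\iint|F_\eps(x-y)|\,d\mu(x)\,d\mu(y)\leq C|F|_*\Eeps[\mu],\qquad\big\||F_\eps|*\mu\big\|_{L^2}^2\leq C|F|_*^2\Eeps[\mu].
\end{equation}
We measure oscillations at scale $\eps$ by
\[
\cD_R[\mu]=\int_{|\eps\xi|\leq R}|\eps\xi|^2\,\widehat W(\eps\xi)\,|\widehat\mu(\xi)|^2d\xi .
\]

\subsection{The entropy estimate}

\begin{lem}\label{lem:entropy}
Under the assumptions of Theorem \ref{thm:convergence}, $\EE\int_0^T\cD_R[\mu_t]\,dt\to0$ for all $R,T>0$.
\end{lem}

\begin{proof}
Let $N<\infty$. The Jacobian $\mathcal J$ of the injective map $(x_i(0))_i\mapsto(x_i(T))_i$ satisfies
\[
\log\mathcal J=-\frac1N\int_0^T\sum_{i\neq k}\Delta\Weps(x_i-x_k)\,dt,\qquad\EE\Big[\mathcal J\prod_i\frac{e^{-\pi|x_i(T)|^2}}{\rho_0(x_i(0))}\Big]\leq1,
\]
by Liouville's formula and a change of variables. Jensen's inequality and \eqref{eq:budget} give
\[
\frac1N\,\EE\log\mathcal J\leq\int\rho_0\log\rho_0+\pi\,\EE\int|x|^2d\mu_T\leq C_T .
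\]
Let $F$ be continuous, with $F,\widehat F\in L^1$ and $F\leq-\Delta W$ away from the origin. Adding the diagonal terms, we obtain
\begin{equation}\label{eq:entropy}
\frac1{(2\pi)^d}\,\EE\int_0^T\!\!\int\widehat F(\eps\xi)|\widehat\mu_t(\xi)|^2d\xi\,dt\leq C_T\eps^2+\frac{T|F(0)|}{N\eps^d}\longrightarrow0 .
\end{equation}
For $N=\infty$, the same argument applied to the map $X_T$ gives \eqref{eq:entropy} without the last term. If $W$ is smooth, the choice $F=-\Delta W$ concludes the proof.

The Morse potential equals $\int_0^\infty w(s)G_s\,ds$, where $\widehat G_s=e^{-s|\xi|^2}$ and $w(s)=c\,s^{(d-1)/2}e^{-s}$. Since $d\geq2$, we have $w(0)=0$ and $w'\geq0$ on $(0,\frac12]$. Away from the origin, $-\Delta W=\int_0^\infty w'(s)G_s\,ds$. So we may take $F=\int_h^\infty w'(s)G_s\,ds$ for any $h\in(0,\frac12)$. We split this integral at $s=\frac12$ and integrate by parts in the unbounded piece, which gives
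\[
\widehat F(\xi)\geq|\xi|^2\int_{1/2}^\infty w(s)e^{-s|\xi|^2}ds-w(h)e^{-|\xi|^2/2}.
\]
Now \eqref{eq:entropy}, \eqref{eq:amalgam}, \eqref{eq:energy} and \eqref{eq:budget} imply $\limsup\EE\int_0^T\cD_R[\mu_t]\,dt\leq C_{R,T}\,w(h)$. We let $h\to0$.
\end{proof}

\subsection{Identification of the flux}

We fix an even Schwartz function $\varphi\geq0$ of unit mass, such that $\widehat\varphi$ is supported in a closed ball on which $\widehat W>0$. Given a probability measure $\mu$, we write $q=\varphi_\eps*\mu$ and $v=-\nabla\Weps*\mu$.

\begin{lem}\label{lem:stress}
For every $\kappa>0$ there are $R$ and $C_\kappa$ such that, for every vector field $\Psi\in C_b^2$,
\[
\Big|\int\Psi\cdot v\,d\mu-\frac12\int q^2\dive\Psi\Big|\leq\|D\Psi\|_{L^\infty}\big(\kappa\Eeps[\mu]+C_\kappa\cD_R[\mu]\big)+C\eps\|D^2\Psi\|_{L^\infty}\Eeps[\mu].
\]
\end{lem}

\begin{proof}
By symmetry, $\int\Psi\cdot v\,d\mu=-\frac12\iint(\Psi(x)-\Psi(y))\cdot\nabla\Weps(x-y)\,d\mu\,d\mu$. We expand $\Psi$ around $x$ in both integrals of the statement. By \eqref{eq:amalgam}, up to an error $C\eps\|D^2\Psi\|_{L^\infty}\Eeps[\mu]$, their difference is
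\[
\frac12\iint D\Psi(x):F_\eps(x-y)\,d\mu(x)\,d\mu(y),\qquad F(z)=-\nabla W(z)\otimes z-(\varphi*\varphi)(z)\,I .
\]
The kernel $F$ is continuous and rapidly decreasing, also for the Morse potential. Hence $|F-F*\phi*\phi|_*$ is as small as we wish if $\phi=\varphi_h$ with $h$ small. By \eqref{eq:amalgam}, we can fix $h$ so that replacing $F$ by $F*\phi*\phi$ costs at most $\frac\kappa2\|D\Psi\|_{L^\infty}\Eeps[\mu]$. What remains is bounded by
\[
\Big|\int\big(\phi_\eps*(D\Psi\,\mu)\big):\big((F*\phi)_\eps*\mu\big)\Big|\leq C_h\|D\Psi\|_{L^\infty}\Eeps[\mu]^{1/2}\,\|(F*\phi)_\eps*\mu\|_{L^2}.
\]
Now $\widehat F=(\widehat W-\widehat\varphi^2)I+\xi\otimes\nabla\widehat W$ vanishes at the origin. It also vanishes at every zero of $\widehat W$, because such a point is a minimum of $\widehat W$ and lies outside the support of $\widehat\varphi$. Choose $R$ with $\operatorname{supp}\widehat\phi\subset B_R$. By compactness, for every $\kappa'>0$ we have $|\widehat F|^2\leq\kappa'+C_{\kappa',R}|\xi|^2\widehat W$ on $\overline B_R$. Plancherel's identity gives
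\[
\|(F*\phi)_\eps*\mu\|_{L^2}^2\leq C_h\kappa'\Eeps[\mu]+C_{\kappa',R}\cD_R[\mu].
\]
We conclude by taking $\kappa'$ small and using Young's inequality.
\end{proof}

The following is a version of Allard's strong constancy lemma \cite{All}, see also \cite{DDG}. Its short proof is recalled in Appendix \ref{app}.

\begin{lem}\label{lem:allard}
Let $P_j\geq0$, $b_j$ and $Q_j$ be smooth scalar, vector and matrix fields with $\nabla P_j=b_j+\dive Q_j$. Assume that $P_j$ and $b_j$ are bounded in $L^1$, and that $Q_j\to0$ in $L^1$. Then $(P_j)$ is precompact in $L^1_{\rm loc}$.
\end{lem}

\begin{lem}[Strong compactness]\label{lem:compactness}
Consider sequences $\eps\to0$ and $\mu\in\mathcal P_2$ such that $\Eeps[\mu]+\int|v|^2d\mu$ is bounded and $\cD_R[\mu]\to0$ for every $R$. Then the sequence $q=\varphi_\eps*\mu$ is precompact in $L^2_{\rm loc}$.
\end{lem}

\begin{proof}
By \eqref{eq:amalgam}, $q$ is bounded in $L^2$. The choice of $\varphi$ gives $\eps\|\nabla q\|_{L^2}\to0$. So there are lengths $l$ with $\eps/l\to0$ and $l\|\nabla q\|_{L^2}\to0$. Lemma \ref{lem:stress}, applied to $\varphi_l*\Psi$, shows that
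\[
\Big|\int\Psi\cdot\Big(\varphi_l*(v\mu)+\frac12\nabla(\varphi_l*q^2)\Big)\Big|\leq o(1)\|D\Psi\|_{L^\infty}
\]
uniformly in $\Psi\in C_c^\infty$. By the Hahn--Banach theorem, the field in brackets is the divergence of a matrix measure whose total variation tends to zero. We convolve once more with $\varphi_l$. Lemma \ref{lem:allard} then shows that $\varphi_l*\varphi_l*q^2$ is precompact in $L^1_{\rm loc}$. Its $L^1$ distance from $q^2$ is at most $Cl\|q\|_{L^2}\|\nabla q\|_{L^2}\to0$. The claim follows since $|q-q'|^2\leq|q^2-q'^2|$ for $q,q'\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
Suppose that $\PP(\sup_{t\leq T_0}d_1(\mu_t,\rho_t)\geq c)\geq c>0$ along a subsequence. By Lemma \ref{lem:entropy}, there are $R_j\to\infty$ with $\EE\int_0^{R_j}\cD_{R_j}[\mu_t]\,dt\to0$. Moreover, $d_1(\mu_0,\rho_0)\to0$ in probability, and the initial energy and second moment have bounded expectations. We can therefore pick one realisation for each $j$ such that $\sup_{t\leq T_0}d_1(\mu_t,\rho_t)\geq c$ and
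\[
d_1(\mu_0,\rho_0)\to0,\qquad\Eeps[\mu_0]+\int|x|^2d\mu_0\leq C,\qquad\int_0^{R_j}\cD_{R_j}[\mu_t]\,dt\to0 .
\]
By \eqref{eq:energy}, these curves are uniformly H\"older continuous in $d_2$. A subsequence converges in $d_1$, locally uniformly in time, to a $d_2$-continuous curve $\rho'$ with $\rho'_0=\rho_0$. The functions $q_t=\varphi_\eps*\mu_t$ are bounded in $L^2$. Hence $q_{t_j}\rightharpoonup\rho'_t$ in $L^2$ whenever $t_j\to t$.

We claim that $\|q_t-\rho'_t\|_{L^2(B)}\to0$ in measure on $[0,T]$, for each ball $B$ and each $T$. If not, then along a subsequence this norm exceeds some $c'>0$ on sets of times of measure $c'$. By Lusin's theorem, $t\mapsto\rho'_t\in L^2$ is continuous on a compact set whose complement in $[0,T]$ has measure less than $c'/2$. By Chebyshev's inequality, this compact set contains times $t_j$ at which the norm exceeds $c'$, $\int|v_{t_j}|^2d\mu_{t_j}$ is bounded, and $\cD_{R_j}[\mu_{t_j}]\to0$. We may assume $t_j\to t$. Then $\rho'_{t_j}\to\rho'_t$ in $L^2$, and Lemma \ref{lem:compactness} gives $q_{t_j}\to\rho'_t$ in $L^2(B)$. This contradiction proves the claim.

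By bounded convergence, $q^2\to(\rho')^2$ in $L^1_{\rm loc}$ in space and time. By \eqref{eq:energy} and \cite[Theorem 5.4.4]{AGS}, a subsequence of the fluxes $v\mu$ converges in distributions to $\rho'v'$, with $\iint|v'|^2\rho'<\infty$. Lemma \ref{lem:stress}, integrated in time, gives $\rho'v'=-\frac12\nabla(\rho')^2$. So $\rho'$ satisfies \eqref{eq:weakPME}, and $\rho'=\rho$ by uniqueness. This contradicts the choice of the realisations.
\end{proof}

\section{Characterisation of the joint limit and of the small interaction range limit}\label{sec:main}

We can now state the two main results.

\begin{thm}[Joint limit]\label{thm:main}
Let $W$ be admissible, and let $\rho_0\in C_c^\infty(\R^d)$ be any probability density. Assume that $N\leq\eps^{-K}$ for some $K>0$. Then the scheme converges from $\rho_0$ if and only if
\[
\widehat W\geq0\qquad\text{and}\qquad N\eps^d\to\infty .
\]
If $\widehat W$ takes a negative value, or if $N\eps^d$ is bounded, then the scheme fails from $\rho_0$ in the sense of Definition \ref{def:convergence}.
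\end{thm}

\begin{thm}[Arbitrary regimes and the small interaction range limit]\label{thm:generic}
Let $W$ be admissible and consider any regime; for smooth $W$ this includes $N\equiv\infty$. The scheme converges from every $\rho_0\in\mathcal P_2\cap L^2$ if and only if \eqref{eq:condition} holds.

Moreover, let $k\geq1$ and $R>0$, and let $\mathcal X$ be the complete metric space of $C^k$ probability densities supported in $\overline B_R$. If \eqref{eq:condition} does not hold, then the data from which the scheme converges form a meagre subset of $\mathcal X$.
\end{thm}

The only missing ingredient is the case in which each particle has a bounded number of neighbours on average.

\begin{prop}\label{prop:sparse}
Let $W$ be admissible and $\rho_0\in\mathcal P_2\cap L^\infty$. If $n=N\eps^d$ is bounded, then $\liminf\Act[\rho_0]>0$.
\end{prop}

\begin{proof}
In the variables $y_i=x_i/\eps$ and $s=t/(n\eps^2)$, the system reads $y_i'=-\sum_{k\neq i}\nabla W(y_i-y_k)$. Choose $z_0\neq0$, a unit vector $\nu$ and numbers $h,c_0\in(0,1)$ such that $-\nu\cdot\nabla W\geq2c_0$ on $B(z_0,3h)$. Set $\tau=2h/c_0$. We say that a particle is \emph{moved} if its displacement exceeds $h$ at some time $s\leq\tau$. For small $\eps$,
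\begin{equation}\label{eq:moved}
\Act[\rho_0]\geq\frac1{Nn}\,\EE\sum_i\int_0^\tau|y_i'|^2ds\geq\frac{h^2}{\tau Nn}\,\EE\,\#\{\text{moved particles}\}.
\end{equation}

Let $\Omega(z)=\sup_{B(z,2)}|\nabla W|$ and $L\geq|z_0|+2$. We say that $i$ is \emph{good} if, at time zero, exactly one other particle $i'$ lies within distance $L$ of $y_i$, and
\[
y_i-y_{i'}\in B(z_0,h),\qquad\sum_{k\neq i,i'}\Omega(y_i-y_k)\leq c_0 .
\]
For given $i\neq i'$, the first of these two conditions has probability at least $c\eps^d$, because the density of $x_i-x_{i'}$ is continuous and positive at the origin. Given $y_i$ and $y_{i'}$, all other particles avoid $B(y_i,L)$ with probability at least $(1-C\eps^dL^d)^N\geq c_L>0$. Conditionally on this, the expectation of the sum is at most $Cn\int_{|z|>L}\Omega$. We fix $L$ so that this is at most $c_0/2$. By Markov's inequality, the expected number of good particles is then at least $cN^2\eps^d=cNn$.

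Let $i$ be good, and suppose that neither $i$ nor $i'$ is moved. Then, on $[0,\tau]$,
\[
\nu\cdot y_i'(s)\geq c_0-\sum_{k\text{ moved}}\Omega\big(y_i(0)-y_k(s)\big).
\]
The integral of the left-hand side is at most $h$, while $c_0\tau=2h$. Hence
\[
h\leq\sum_{k\text{ moved}}\int_0^\tau\Omega\big(y_i(0)-y_k(s)\big)\,ds .
\]
A unit ball contains the initial positions of at most two good particles. It follows that $\sum_{i\text{ good}}\Omega(y_i(0)-y)\leq C$ for every $y$, and that each particle equals $i'$ for at most $C$ good indices $i$. Summing over $i$, we find $\#\{\text{good}\}\leq C\,\#\{\text{moved}\}$. With \eqref{eq:moved}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Sufficiency is contained in Theorem \ref{thm:convergence}. If $N\eps^d$ is bounded along a subsequence, the scheme fails along it by Proposition \ref{prop:sparse} and Lemma \ref{lem:criterion}. Suppose now that $\widehat W$ takes a negative value, so that $W$ is smooth. Every subsequence has a further subsequence along which $N\eps^d$ is bounded or tends to infinity. By Propositions \ref{prop:sparse} and \ref{prop:instability}(a), no subsequence of $\Act[\rho_0]$ tends to zero. Lemma \ref{lem:criterion} concludes the proof.
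\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
In view of Theorem \ref{thm:convergence} and Baire's theorem, it is enough to prove the last assertion. If $N\eps^d$ has a bounded subsequence, Proposition \ref{prop:sparse} and Lemma \ref{lem:criterion} exclude convergence from every datum in $\mathcal X$. So we assume that $N\eps^d\to\infty$ and that $\widehat W$ takes a negative value.

Set $K=2k+2$. After passing to a subsequence, either $N\eps^d\leq\eps^{-2K}$ for all $j$, or $N\eps^d\geq\eps^{-2K}$ for all $j$. For $M\in\mathbb N$, let $\delta_M$ be the smaller of the constants $\delta(W,2K,M,R)$ and $\delta(W,K,M,R)$ of Proposition \ref{prop:instability}. For $J\in\mathbb N$, set
\[
\mathcal O_{M,J}=\big\{\rho_0\in\mathcal X:\|\rho_0\|_{C^1}>M\big\}\cup\bigcup_{j\geq J}\big\{\rho_0\in\mathcal X:\mathcal A_{N_j,\eps_j}[\rho_0]>\delta_M\big\}.
\]
For fixed $N$ and $\eps$, the functional $\Act$ is continuous on $\mathcal X$. Indeed, for $N<\infty$ it is the integral of a bounded function against $\rho_0^{\otimes N}$, and for $N=\infty$ we use the continuous dependence of $\mu_t$ on $\mu_0$. Hence $\mathcal O_{M,J}$ is open.

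Let $\rho_0\in\mathcal X$ be smooth with $\|\rho_0\|_{C^1}\leq M$. In the first case, $\rho_0\in\mathcal O_{M,J}$ by Proposition \ref{prop:instability}(a). In the second case, $\rho_0^\vartheta\in\mathcal O_{M,J}$ for large $j$ by Proposition \ref{prop:instability}(b), and $\|\rho_0^\vartheta-\rho_0\|_{C^k}=O(\eps)$. Smooth densities are dense in $\mathcal X$, by dilation and mollification. So $\mathcal O_{M,J}$ is dense.

Every $\rho_0$ in the residual set $\bigcap_{M,J}\mathcal O_{M,J}$ satisfies $\limsup\Act[\rho_0]>0$. By Lemma \ref{lem:criterion}, the scheme fails from $\rho_0$ along a subsequence.
\end{proof}

\appendix

\section{Proofs of the auxiliary lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:background}]
Here implicit constants may depend on all derivatives of $\rho_0$. Fix an integer $J>K$. We consider the Taylor polynomial $\bar\rho(t)=\sum_{k\leq J}t^k\rho^{(k)}$ of the solution of \eqref{eq:nonlocal}, given by
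\[
\rho^{(0)}=\rho_0,\qquad(k+1)\rho^{(k+1)}=\sum_{i=0}^k\dive\big(\rho^{(i)}\,\Weps*\nabla\rho^{(k-i)}\big).
\]
For $t\leq1$, all derivatives of $\bar\rho$ and of $\bar v=-\Weps*\nabla\bar\rho$ are bounded uniformly in $\eps$. Moreover $\partial_t\bar\rho+\dive(\bar\rho\bar v)=O(t^J)$ in $L^\infty$. Let $\overline X_t$ be the flow of $\bar v$. The difference $\phi_t=(\overline X_t)_\#\rho_0-\bar\rho(t)$ solves the continuity equation with velocity $\bar v$, zero datum and source $O(t^J)$. Thus $\|\phi_t\|_{L^\infty}=O(t^J)$.

Set $\overline Y(a,s)=\eps^{-1}\overline X_{\eps^2s}(\eps a)$. It satisfies the stated equation with
\[
\bar r(a,s)=\int\nabla W\big(\overline Y(a,s)-y\big)\,\phi_{\eps^2s}(\eps y)\,dy .
\]
Since $\eps^2S\leq\eps$, we have $|\bar r|+|D\bar r|=O(\eps^J)=o(n^{-1})$. Finally, $\partial_s\overline Y(a,s)=\eps\,\bar v(\overline X_{\eps^2s}(\eps a),\eps^2s)$. This field and its derivatives in $a$ are $O(\eps)=o(n^{-\gamma}/S)$.
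\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]\mbox{}\\
\underline{Ad (i):} Case (b) is obvious. In case (a), $V(\tau)^2=(2\pi)^{-d}\int|\xi|^2\widehat W^2e^{2\tau\omega}d\xi$. Hence $\log V$ is convex. Its derivative is an average of the bounded function $\omega$, and it increases to $\lambda$. This gives (i).

\smallskip\noindent\underline{Ad (ii):} Let $\Gamma^*_\tau=\sup_{\tau'\leq\tau}|\Gamma_{\tau'}|$ and $C_0=\int|D^2W|e^{2|z|}dz$. The exponential series gives $\int\Gamma_\tau^*e^{2|z|}dz\leq e^{C_0\tau}$. So the region $|z|>C_0\tau$ contributes at most $1$. Next, $|\partial_\tau\widehat\Gamma_\tau|=|\omega|e^{\tau\omega}$, whence $\|\Gamma_\tau^*\|_{L^2}\leq\int_0^\tau\|\partial_\tau\Gamma_{\tau'}\|_{L^2}d\tau'\leq Ce^{\lambda\tau}$. By the Cauchy--Schwarz inequality, the region $|z|\leq C_0\tau$ contributes at most $C\tau^{d/2}e^{(\lambda+2\alpha C_0)\tau}$. It suffices to take $2\alpha C_0<\kappa$.

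\smallskip\noindent\underline{Ad (iii) and (iv):} We first observe that, for all integers $i,k\geq0$,
\begin{equation}\label{eq:g}
\big\|(1+|z|)^kD^ig_\tau\big\|_{L^2}\leq C_{i,k}(1+\tau)^kV(\tau).
\end{equation}
Indeed, the derivatives of order at most $k$ of $\widehat{D^ig_\tau}$ are bounded by $(1+\tau)^ke^{\tau\omega}$ times a fixed rapidly decreasing function. On the compact set $\{\omega\geq\lambda/2\}$ this is at most $C(1+\tau)^k|\widehat g_\tau|$, and $\|g_\tau\|_{L^2}\leq CV(\tau)$ in both cases. On the complement we use $e^{\tau\omega}\leq e^{\lambda\tau/2}\leq CV(\tau)$.

In case (a), $\int F\,d\eta$ is the centred version of $n^{-1}\sum_{i}F(y_i)$, where the $y_i$ are independent with density $\eps^d\varrho$. Rosenthal's inequality \cite{Ros} states that $\|\sum\xi_i\|_p\leq C_p\big((\sum\|\xi_i\|_2^2)^{1/2}+(\sum\|\xi_i\|_p^p)^{1/p}\big)$ for independent centred variables $\xi_i$. It gives
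\begin{equation}\label{eq:rosenthal}
\Big\|\int F\,d\eta\Big\|_p\leq C_pn^{-1/2}\big(\|F\|_{L^2}+\|F\|_{L^p}\big).
\end{equation}
With \eqref{eq:g} for $k=0$ and Sobolev's embedding, this proves the first and third bounds in (iii). For (iv), let $G=\int_0^1g_{\tau+\varrho(a)s}\,ds$. As $\omega$ is bounded, $|\widehat G|\geq c|\widehat g_\tau|$. Using \eqref{eq:g} and $|D\varrho|\leq C\eps$, we get
\[
n\,\|G*\eta(a)\|_2^2=(|G|^2*\varrho)(a)-\eps^d|G*\varrho(a)|^2\geq\big(c-C\eps S^{2d}\big)V(\tau)^2,
\]
which proves (iv).

In case (b) we write $\eta=\eta_0+\eta_1$, where $\eta_0(b)=n^{-1/2}\varrho(b)(\cos(\xi_*\cdot b+\vartheta)-c_\vartheta)$ and $\eta_1$ is the sampling error. Conditionally on $\vartheta$, the measure $\eta_1$ obeys \eqref{eq:rosenthal} with $n^{-1/2}$ replaced by $(N\eps^d)^{-1/2}\leq n^{-1}$. It is therefore negligible in (iii) and (iv). The first bound in (iii) is clear for $\eta_0$. An integration by parts gives $|c_\vartheta|\leq C\eps$. By \eqref{eq:g}, for $i\leq d+1$,
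\[
n^{1/2}D^ig_\tau*\eta_0(a)=\varrho(a)\,\widehat W(\xi_*)\,e^{\lambda\tau}\,D_a^{i+1}\cos(\xi_*\cdot a+\vartheta)+O\big(\eps S^{d+1}e^{\lambda\tau}\big).
\]
This gives the third bound in (iii). Averaging over $\vartheta$ gives (iv).

It remains to estimate $\beta$, in both cases. Divide $\R^d$ into cubes $Q$ of side $h\leq1$, and replace the test function by a constant on each of them. Then
\[
\beta(a)\leq C\sum_Qe^{-\operatorname{dist}(a,Q)}|\eta(Q)|+Ch\int e^{-|a-b|}\,d(m+\varrho)(b).
\]
The first bound in (iii) yields $\|\beta(a)\|_p\leq C_p(h^{-d}n^{-1/2}+h)$. We take $h=n^{-1/(2d+2)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:allard}]
After multiplying by a cut-off and changing $b_j$, we may assume that all fields are supported in a fixed ball. Let $G$ be the fundamental solution of the Laplacian. Then $P_j=P_j'+P_j''$, with $P_j'=G*\dive b_j$ and $P_j''=G*\dive\dive Q_j$. The sequence $P_j'$ is precompact in $L^1_{\rm loc}$, because $\nabla G\in L^1_{\rm loc}$. The sequence $P_j''$ tends to zero in distributions. It also tends to zero in measure, by the Calder\'on--Zygmund weak $(1,1)$ inequality. Since $P_j\geq0$, the negative part of $P_j''$ is bounded by $|P_j'|$. It is thus locally equi-integrable, and tends to zero in $L^1_{\rm loc}$. Testing $P_j''$ with nonnegative cut-offs shows that the positive part does too.
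\end{proof}

\end{document}
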